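\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\newtheorem*{TD}{Theorem D}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Nm}{\operatorname{N}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Real surfaces and stable birational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08, 14J26, 14P05, 11E25}

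\begin{document}

\begin{abstract}
Geometrically rational real surfaces whose real locus has two connected components form a one-parameter family of birational classes. We prove that they all become birational after multiplication by $\PP^{6}$. Thus birational cancellation fails for surfaces over $\R$, and there are exactly two stable birational classes of smooth real cubic surfaces. We classify the same family up to stable birational equivalence over every real closed field: there is a single class if and only if the field is archimedean. We also prove analogues in higher dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two varieties are \emph{stably birational} if they become birational after multiplication by projective spaces. The birational form of Zariski's cancellation problem asks whether stably birational varieties of the same dimension are birational. This is true for complex surfaces. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{bcss} constructed stably rational, non-rational surfaces over every field of characteristic different from $2$ having a Galois extension with group $S_{3}$.

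No such example exists over $\R$, where a stably rational surface is rational by a theorem of Comessatti \cite{com}. Colliot-Th\'el\`ene \cite{ct} proved the same for all surfaces split by a cyclic extension. For real surfaces which are not rational, the cancellation problem has, as far as we know, remained open.

\subsection{Real surfaces}

The number $m(X)$ of connected components of the real locus of a smooth projective model of $X$ is a stable birational invariant. A geometrically rational real surface with $m(X)\le 1$ is determined by this number up to birational equivalence. Moduli appear for $m(X)=2$: such a surface is birational to
\[S_{\lambda}\colon\quad z_{1}^{2}+z_{2}^{2}=x(x+1)(\lambda-x)\]
for exactly one real number $\lambda>0$. We show that nothing of this parameter survives stabilization.

\begin{TA}[\ref{surfaces}]
Let $X,Y$ be geometrically rational surfaces over $\R$ with $m(X)\le 2$. They are stably birational if and only if $m(X)=m(Y)$, and in this case $X\times\PP^{6}$ is birational to $Y\times\PP^{6}$.

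In particular, birational cancellation fails for real surfaces, and smooth real cubic surfaces form exactly two stable birational classes.
\end{TA}

\subsection{Sums of squares}

Let $r\ge 2$ be a power of $2$. For a non-zero polynomial $P$, write $X_{P}$ for the variety
\[z_{1}^{2}+\dots+z_{r}^{2}=P.\]
Theorem A follows from the case $r=2$ of the next result.

\begin{TB}[\ref{real}]
Let $P,Q\in\R[x]$ be non-zero, and assume $m(X_{P})\le r/2+1$. Then $X_{P}$ and $X_{Q}$ are stably birational if and only if $m(X_{P})=m(X_{Q})$.
\end{TB}

The use of torsors to produce stable birational equivalences comes from \cite{bcss}. For $r=2$ and two components, the auxiliary varieties in our proof are, up to stable birational equivalence, universal torsors over Ch\^atelet surfaces. Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{css} proved that these are rational as soon as they have a point. We construct one variety which is a family of such torsors in two ways, once for $P$ and once for $Q$. Both families need a rational section, and this is provided by increasing polynomials carrying the roots of $P$ to those of $Q$ and back.

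We do not settle the case of surfaces with three or more components. The bound on $m$ is needed only for Lemma \ref{linear}. Colliot-Th\'el\`ene and Sansuc \cite{cs} asked whether universal torsors with a point over geometrically rational surfaces are stably rational, and a positive answer would remove the bound from Theorem B for $r=2$.

\subsection{Non-archimedean fields}

Our interpolation argument uses the archimedean property of $\R$. It cannot be avoided, and we determine exactly what happens without it.

\begin{TC}[\ref{nonarch}]
Let $R$ be a real closed field and $\lambda,\mu\in R$ positive. The surfaces $S_{\lambda}$ and $S_{\mu}$ are stably birational over $R$ if and only if, for every convex subring $\cO\subseteq R$,
\[\lambda\in\cO\iff\mu\in\cO\qquad\text{and}\qquad\lambda^{-1}\in\cO\iff\mu^{-1}\in\cO.\]
\end{TC}

For instance, there are three classes over the field of real Puiseux series. Theorem C also implies that the birational maps of Theorem A cannot be chosen of bounded degree, see Corollary \ref{unbounded}. In dimension at least three, non-archimedean real closed fields have been used to obstruct rationality and stable rationality by Benoist and Pirutka \cite{bp} and by Colliot-Th\'el\`ene, Pirutka and Scavia \cite{cps}.

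\subsection{Isotopies}

Theorem B says that the real roots of $P$ can be moved freely as long as they do not collide. There is a version in several variables. Call a non-constant real polynomial \emph{elliptic} if its homogeneous part of top degree has no non-trivial real zero.

\begin{TD}[\ref{isotopy}]
Let $F_{1},\dots,F_{s}$ be elliptic polynomials in $d\ge 2$ variables. Assume $r\ge 2^{d}$ and $r\ge\sum\deg F_{i}-2$. Move each $F_{i}$ along its own path of affine transformations of $\R^{d}$, so that the real zero sets are pairwise disjoint at all times. Then the stable birational class of $X_{F_{1}\cdots F_{s}}$ does not change.
\end{TD}

\section{Notations and preliminaries}

Fields have characteristic $0$ and varieties are geometrically integral. The letter $R$ denotes a real closed field, and ``component'' means semi-algebraically connected component. Our reference for real algebraic geometry is \cite{bcr}.

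We fix a power of two $r\ge 2$ and set $q(z)=z_{1}^{2}+\dots+z_{r}^{2}$. If $F$ is a field, or a finite product of fields, $D(F)$ is the set of units of $F$ represented by $q$. We use the following facts, see \cite[Chapters VII, X, XI]{lam}.
\begin{itemize}
\item (Pfister) If $c\in D(F)$, then $cq$ is isometric to $q$ over $F$. Hence $D(F)$ is a group, and the affine quadrics $q=a$ and $q=b$ are isomorphic whenever $a/b\in D(F)$.
\item (Knebusch) If $E$ is a finite \'etale algebra over a field $F$, the norm maps $D(E)$ into $D(F)$.
\item (Pfister) In a field of transcendence degree $d$ over $R$, an element which is positive in every ordering is a sum of $2^{d}$ squares. In particular, a non-zero function in $R(x)$ with no negative value belongs to $D(R(x))$.
\end{itemize}

\subsection{Components and orderings}

Let $X$ be a smooth projective variety over $R$. An ordering of $R(X)$ determines an ultrafilter of semi-algebraic subsets of $X(R)$, so it lies on exactly one component. Every component carries an ordering. We say that two orderings are \emph{linked} if they lie on the same component. The following is standard.

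\begin{lemma}\label{linked}
Being linked depends only on the extension $F=R(X)$ of $R$. Two orderings of $F(t)$ are linked if and only if their restrictions to $F$ are linked. In particular, the number $m(X)$ of components is a stable birational invariant.
\begin{proof}
A birational map $X\dashrightarrow Y$ of smooth projective varieties is defined outside a closed subset of codimension at least $2$. Removing this subset does not disconnect any component of $X(R)$, so each component is mapped into a single component of $Y(R)$. Applying this also to the inverse map gives the first statement. The second holds because $\PP^{1}(R)$ is connected.
\end{proof}
\end{lemma}

\begin{lemma}\label{normal}
Let $P\in R[x]$ be non-zero and $m=m(X_{P})$. Then $X_{P}$ is birational to
\begin{equation}\label{nf}
q(z)=-(x-a_{1})\cdots(x-a_{2m})
\end{equation}
for some $a_{1}<\dots<a_{2m}$ in $R$. Two orderings of the function field of \eqref{nf} are linked if and only if they place $x$ in the same interval $[a_{2i-1},a_{2i}]$.
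\begin{proof}
For any $m$, the variety \eqref{nf} is smooth. Its real locus is closed and bounded, with one component over each interval $[a_{2i-1},a_{2i}]$. This locus is both closed and dense in the real locus of a smooth compactification, so the two coincide. It remains to put $X_{P}$ in the form \eqref{nf} for some $m$.

If $P$ has no negative value, then $P\in D(R(x))$ and $X_{P}$ is rational, as is \eqref{nf} for $m=1$. Otherwise, change the coordinate on $\PP^{1}$ so that a point where $P<0$ goes to infinity. Removing square factors and positive quadratic factors, which lie in $D(R(x))$, gives \eqref{nf}.
\end{proof}
\end{lemma}

For any $r$ and any positive $\lambda\in R$, write $S_{\lambda}$ for the variety
\[q(z)=x(x+1)(\lambda-x).\]
Sending $a_{1},a_{2},a_{3}$ to $\infty,-1,0$, we see that these are, up to birational equivalence, exactly the $X_{P}$ with two components. The two classes of linked orderings of $R(S_{\lambda})$ are given by
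\begin{equation}\label{two}
x<-1\qquad\text{and}\qquad 0<x<\lambda.
\end{equation}

\subsection{Birational classification of real surfaces}

The next theorem goes back to Comessatti and Iskovskikh. See \cite{com,kol} for (i) and \cite{isk,bm} for (ii).

\begin{theorem}\label{comessatti}
Let $R=\R$ and $r=2$.
\begin{enumerate}[(i)]
\item A geometrically rational surface is birational to a surface \eqref{nf}, to a del Pezzo surface of degree $2$ with four components, or to a del Pezzo surface of degree $1$ with five components.
\item Two surfaces \eqref{nf} with $m\ge 2$ are birational if and only if an automorphism of $\PP^{1}_{\R}$ carries the union of the intervals $[a_{2i-1},a_{2i}]$ of the first to that of the second.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{distinct}
Let $R=\R$ and $r=2$. If $S_{\lambda}$ is birational to $S_{\mu}$, then $\lambda=\mu$.
\begin{proof}
An automorphism as in (ii) preserves or reverses the cyclic order of the four endpoints, and it respects the intervals. Hence it maps $(\infty,-1,0,\lambda)$ to $(\infty,-1,0,\mu)$, possibly up to a double transposition. Double transpositions do not change the cross-ratio.
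\end{proof}
\end{corollary}

\section{A criterion for stable birational equivalence}

In this section $k$ is any field and $E$ is an \'etale $k$-algebra of degree $n$, with norm $\Nm$. We write $E_{F}=E\otimes_{k}F$, and $\A(V)$ for the affine space of a vector space $V$. Only the case $E=k^{n}$ is needed for Theorems A, B and C.

\begin{definition}
A \emph{pencil} is a polynomial $\ell=\alpha x+\beta\in E[x]$ which is a unit in $E_{k(x)}$, with $\alpha,\beta$ linearly independent over $k$. For two pencils, we write $\ell\to\ell'$ if there is a non-constant $\phi\in k(x)$ such that
\[\ell'(\phi(x))/\ell(x)\in D(E_{k(x)}).\]
\end{definition}

Since $D(E_{k(x)})$ is a group, composition of rational functions shows that this relation is transitive.

\begin{theorem}\label{criterion}
Assume that $n$ is even and $n\le r+2$. Let $\ell,\ell'$ be pencils with $\ell\to\ell'$ and $\ell'\to\ell$. Let $c\in k^{*}$, and set $P=c\Nm(\ell)$ and $Q=c\Nm(\ell')$. Then $X_{P}\times\PP^{N}$ is birational to $X_{Q}\times\PP^{N}$, where $N=(r-1)n+2$.
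\end{theorem}

The geometric input is the classical projection of an intersection of quadrics from a linear subspace. For two quadrics containing a line, see \cite{css}.

\begin{lemma}\label{linear}
Let $\Lambda\subseteq E$ be a $k$-subspace of codimension at most $r$ containing $1$. Then
\[T=\{w\in\A(E)^{r}\mid q(w)\in\Lambda,\ q(w)\text{ is a unit}\}\]
is a rational variety over $k$.
\begin{proof}
The map $q$ from $T$ to the open set of units of $\A(\Lambda)$ is smooth. Its geometric fibres are products of $n$ smooth affine quadrics, which are irreducible because $r\ge 2$. Thus $T$ is a variety.

Let $\pi\colon E\to E/\Lambda$ be the projection. Choose a decomposition $E=k\oplus E_{0}$ and write accordingly $w_{j}=v_{j}+u_{j}$ for $j=1,\dots,r$. Since $\pi(1)=0$, the condition $q(w)\in\Lambda$ reads
\begin{equation}\label{lin}
2\sum_{j}v_{j}\pi(u_{j})=-\pi(q(u)).
\end{equation}
This is a linear system in $v$. Let $T'$ be the set of its solutions for which the elements $\pi(u_{j})=\pi(w_{j})$ span $E/\Lambda$. It is a torsor under a vector bundle over an open subset of $\A(E_{0})^{r}$, hence it is rational if it is not empty. Both $T$ and $T'$ are open in the scheme defined by \eqref{lin}, so it suffices to show that they meet.

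For this, we may assume that $k$ is algebraically closed and $E=k^{n}$. Regard $w$ as an $n\times r$ matrix with columns $w_{j}$. Let $e\le r$ be the codimension of $\Lambda$, and let $\Delta(w)$ be the determinant whose columns are $w_{1},\dots,w_{e}$ and a fixed basis of $\Lambda$. It is a non-zero polynomial, of degree at most $1$ in each row of $w$. The quadric $q=1$ in $\A^{r}$ lies in no affine hyperplane. Starting from a matrix with $\Delta\neq 0$, we can therefore replace its rows one at a time by points of this quadric while keeping $\Delta\neq 0$. The resulting matrix has $q(w)=1$ and lies in $T\cap T'$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $W$ be the scheme of points $(x,y,s,w)\in\A^{2}\times\G_{m}\times\A(E)^{r}$ such that $\ell(x)$ and $\ell'(y)$ are units and
\begin{equation}\label{corr}
s\,\ell'(y)=\ell(x)\,q(w).
\end{equation}
It is smooth over an open subset of $\A^{2}\times\G_{m}$, with geometrically irreducible fibres of dimension $(r-1)n$. Hence it is a variety of dimension $N+1$.

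{\bf Step 1. The field $k(W)$ is purely transcendental over $F=k(x)$.} Let $\phi\in F$ be a function giving $\ell\to\ell'$. The forms $\ell(x)q$ and $\ell'(\phi)q$ are isometric over $E_{F}$. After an $E_{F}$-linear change of the variables $w$, equation \eqref{corr} becomes
\[q(w)=s\,\ell'(y)/\ell'(\phi).\]
Write $\ell'=\alpha'x+\beta'$ and consider the plane
\[\Lambda=\ell'(\phi)^{-1}(F\alpha'+F\beta')\subseteq E_{F}.\]
It contains $1$ and has codimension $n-2\le r$. The map $(y,s)\mapsto s\,\ell'(y)/\ell'(\phi)$ is an open immersion into $\A(\Lambda)$. So the generic fibre of $x\colon W\to\A^{1}$ is a non-empty open subset of the variety $T$ of Lemma \ref{linear}, taken over $F$.

{\bf Step 2. The field $k(W)$ is purely transcendental over $k(y)$.} The involution $s'=1/s$, $w'=w/q(w)$ turns \eqref{corr} into $s'\ell(x)=\ell'(y)q(w')$. Now apply Step 1 with the two pencils exchanged.

{\bf Step 3. Conclusion.} Taking norms in \eqref{corr} gives
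\[Q(y)/P(x)=s^{-n}\Nm(q(w)).\]
The right hand side is in $D(k(W))$, because $n$ is even. Thus the quadrics $q(z)=P(x)$ and $q(z)=Q(y)$ are isomorphic over $k(W)$. By Step 1, the function field of the first is that of $X_{P}\times\PP^{N}$. By Step 2, the function field of the second is that of $X_{Q}\times\PP^{N}$.
\end{proof}

\section{Stable birational classes over the real numbers}

We now prove Theorems A and B.

\begin{theorem}\label{real}
Let $P,Q\in\R[x]$ be non-zero, and assume $m=m(X_{P})\le r/2+1$. Then $X_{P}$ and $X_{Q}$ are stably birational if and only if $m(X_{Q})=m$. In this case $X_{P}\times\PP^{N}$ is birational to $X_{Q}\times\PP^{N}$ for $N=2m(r-1)+2$.
\end{theorem}

The hypothesis of Theorem \ref{criterion} is supplied by a classical interpolation result, see \cite{wol}. We recall a proof.

\begin{lemma}\label{interpolation}
Given real numbers $a_{1}<\dots<a_{n}$ and $b_{1}<\dots<b_{n}$, there is a polynomial $\phi$, strictly increasing on $\R$, with $\phi(a_{i})=b_{i}$ for all $i$.
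\begin{proof}
For a continuous function $h$ on $[a_{1},a_{n}]$, let $I(h)\in\R^{n-1}$ be the vector of its integrals over the intervals $[a_{i},a_{i+1}]$. The vectors $I(h)$ with $h$ a polynomial positive on all of $\R$ form a convex set $C$.

Every vector with positive entries is $I(h)$ for some continuous $h\ge 0$. By the Weierstrass theorem applied to $\sqrt{h}$, such an $h$ is a uniform limit of polynomials $p^{2}+\epsilon$ with $\epsilon>0$. A convex set contains the interior of its closure, so $C$ contains every vector with positive entries. Choose a positive polynomial $h$ with $I(h)=(b_{i+1}-b_{i})_{i}$ and set $\phi(x)=b_{1}+\int_{a_{1}}^{x}h$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{real}]
The condition is necessary by Lemma \ref{linked}. Conversely, by Lemma \ref{normal} we may assume
\[P=-\prod_{i=1}^{2m}(x-a_{i}),\qquad Q=-\prod_{i=1}^{2m}(x-b_{i}),\]
with the roots in increasing order. If $m=0$ then $P=Q$, so let $m\ge 1$. Take $E=\R^{2m}$, $\ell=(x-a_{i})_{i}$ and $\ell'=(x-b_{i})_{i}$. For $\phi$ as in Lemma \ref{interpolation}, each polynomial $(\phi(x)-b_{i})/(x-a_{i})$ is non-negative on $\R$. Hence $\ell\to\ell'$, and $\ell'\to\ell$ by symmetry. We conclude by Theorem \ref{criterion}.
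\end{proof}

\begin{corollary}\label{surfaces}
Let $X,Y$ be geometrically rational surfaces over $\R$ with $m(X)\le 2$. They are stably birational if and only if $m(X)=m(Y)$, and in this case $X\times\PP^{6}$ is birational to $Y\times\PP^{6}$.

In particular, birational cancellation fails for real surfaces, and smooth real cubic surfaces form exactly two stable birational classes.
\begin{proof}
Necessity is Lemma \ref{linked}. If $m(X)=m(Y)\le 2$, both surfaces are birational to surfaces \eqref{nf} by Theorem \ref{comessatti}, and Theorem \ref{real} applies with $r=2$ and $N\le 6$. So the surfaces $S_{\lambda}$ are all stably birational, while no two of them are birational by Corollary \ref{distinct}. Finally, the real locus of a smooth cubic surface has one or two components, and both cases occur \cite{kol}.
\end{proof}
\end{corollary}

\section{Real closed fields}

A convex subring of an ordered field is a valuation ring. Its maximal ideal is convex, and its residue field inherits an ordering. If the field is real closed, so is the residue field.

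We prove Theorem C for every $r$.

\begin{theorem}\label{nonarch}
Let $\lambda,\mu\in R$ be positive. Then $S_{\lambda}$ and $S_{\mu}$ are stably birational over $R$ if and only if, for every convex subring $\cO\subseteq R$,
\begin{equation}\label{same}
\lambda\in\cO\iff\mu\in\cO\qquad\text{and}\qquad\lambda^{-1}\in\cO\iff\mu^{-1}\in\cO.
\end{equation}
\end{theorem}

The two implications are Propositions \ref{sufficient} and \ref{necessary}.

\subsection{Moving the parameter}

Take $E=R^{4}$ and $\ell_{\lambda}=(1,x+1,x,\lambda-x)$, and abbreviate $\ell_{\lambda}\to\ell_{\mu}$ to $\lambda\to\mu$. This means that there is a non-constant $\phi\in R(x)$ such that
\[\phi+1,\quad\phi,\quad\phi-\mu\qquad\text{have the signs of}\qquad x+1,\quad x,\quad x-\lambda\]
at all but finitely many points of $R$.

\begin{lemma}\label{moves}
Let $\lambda,\mu\in R$ be positive.
\begin{enumerate}[(i)]
\item If $\lambda\to\mu$, then $\lambda^{-1}\to\mu^{-1}$.
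\item If $\lambda/2\le\mu\le\max(2\lambda,\lambda^{3})$, then $\lambda\to\mu$.
\item If $\lambda\ge 16$, then $\lambda\to\lambda^{3/4}$.
\end{enumerate}
\begin{proof}
(i) Replace $\phi(x)$ by $-\phi(-\lambda x)/\mu$.

(ii) For $0\le c\le 1$, let $\phi=x+cx(x+1)^{2}$. Then
\[\phi/x=1+c(x+1)^{2}>0,\qquad(\phi+1)/(x+1)=1+cx(x+1)\ge 3/4.\]
Since $\phi$ is negative for $x<0$ and strictly increasing for $x\ge 0$, we get $\lambda\to\phi(\lambda)$. As $c$ varies, $\phi(\lambda)$ takes every value between $\lambda$ and $\lambda^{3}+2\lambda^{2}+2\lambda$. This settles the case $\mu\ge\lambda$. The case $\lambda/2\le\mu\le\lambda$ follows from it by (i).

(iii) Write $\lambda=M^{4}$ with $M\ge 2$. Set $u=x+1$ and
\[\phi=x\cdot\frac{u^{2}/M+M^{2}}{u^{2}+M^{2}}=\frac{x}{M}+\Bigl(1-\frac{1}{M}\Bigr)g,\qquad g=\frac{M^{2}x}{u^{2}+M^{2}}.\]
Clearly $\phi$ has the sign of $x$. Next,
\[\frac{\phi+1}{x+1}=\frac{u^{2}/M+(1-1/M)u+M^{2}}{u^{2}+M^{2}}\]
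is positive, since the numerator has discriminant $(1-1/M)^{2}-4M<0$. For $x>0$ we have
\[0\le g\le\frac{M}{2},\qquad g'=\frac{M^{2}(M^{2}+1-x^{2})}{(u^{2}+M^{2})^{2}}\ge-\frac{M^{2}}{x^{2}}.\]
The first estimate gives $M^{3}\le\phi(\lambda)\le 2M^{3}$, and $\phi(x)\le 3M/2<M^{3}$ for $x\le M^{2}$. The second shows that $\phi$ is strictly increasing for $x\ge M^{2}$. Hence $\phi-\phi(\lambda)$ has the sign of $x-\lambda$, and $\lambda\to\phi(\lambda)$. By (ii), $\phi(\lambda)\to M^{3}$.
\end{proof}
\end{lemma}

\begin{proposition}\label{sufficient}
If \eqref{same} holds for every $\cO$, then $S_{\lambda}\times\PP^{4r-2}$ is birational to $S_{\mu}\times\PP^{4r-2}$.
\begin{proof}
By Theorem \ref{criterion} and symmetry, it is enough to prove $\lambda\to\mu$. Let $\cO_{0}$ be the ring of elements whose absolute value is bounded by an integer. If $\lambda$ is a unit of $\cO_{0}$, so is $\mu$. Then $2^{-j}\le\mu/\lambda\le 2^{j}$ for some integer $j$, and we apply Lemma \ref{moves}(ii) repeatedly.

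Otherwise, by Lemma \ref{moves}(i) we may assume $\lambda\notin\cO_{0}$, so that $\mu\notin\cO_{0}$. The smallest convex subring containing $\lambda$ consists of the elements whose absolute value is bounded by a power of $\lambda$, and likewise for $\mu$. So $\mu\le\lambda^{j}$ and $\lambda\le\mu^{j}$ for some integer $j$. Iterating Lemma \ref{moves}(iii), we find a positive rational number $e$ with $\lambda\to\lambda^{e}$ and $\lambda^{e}\le\mu$. Since $\mu$ is bounded by a power of $\lambda^{e}$, finitely many applications of Lemma \ref{moves}(ii) give $\lambda^{e}\to\mu$.
\end{proof}
\end{proposition}

\subsection{Two invariants}

Fix a convex subring $\cO\subseteq R$ with residue field $\kappa$. We measure how close two components are, as seen from $\cO$.

\begin{definition}
Let $F$ be the function field of a variety over $R$. We say that $F$ has property $(\mathrm{A})$ if there are two orderings of $F$ which are not linked and a valuation ring $\cV$ of $F$, convex for both, with $\cV\cap R=\cO$. We say that $F$ has property $(\mathrm{B})$ if these can be chosen so that the two orderings induce the same ordering on the residue field of $\cV$.
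\end{definition}

\begin{lemma}\label{invariance}
Properties $(\mathrm{A})$ and $(\mathrm{B})$ are stable birational invariants.
\begin{proof}
We have to compare $F$ and $F(t)$. By Lemma \ref{linked}, orderings and a valuation ring which prove one of the properties for $F(t)$ restrict to data which prove it for $F$. Conversely, given such data on $F$, extend the two orderings by making $t$ positive and smaller than every positive element of $F$. Replace $\cV$ by its inverse image under evaluation at zero, $F[t]_{(t)}\to F$. This valuation ring is convex for both extensions. Its residue field and the induced orderings are unchanged.
\end{proof}
\end{lemma}

\begin{proposition}\label{necessary}
The field $F=R(S_{\lambda})$ has property $(\mathrm{A})$ if and only if $\lambda^{-1}\in\cO$. It has property $(\mathrm{B})$ if and only if $\lambda\notin\cO$. Hence \eqref{same} holds whenever $S_{\lambda}$ and $S_{\mu}$ are stably birational.
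\begin{proof}
Take two orderings which are not linked and a ring $\cV$ as in the definition. By \eqref{two}, we may assume $x<-1$ in the first ordering and $0<x<\lambda$ in the second.

If $\lambda^{-1}\notin\cO$, the second ordering puts $x$ in the maximal ideal of $\cV$, contradicting $x<-1$ in the first. So $(\mathrm{A})$ fails. If $\lambda\in\cO$, the second ordering gives $x\in\cV$. The residue of $x$ is at most $-1$ in one induced ordering and at least $0$ in the other. So $(\mathrm{B})$ fails.

It remains to prove $(\mathrm{A})$ when $\lambda$ is a unit of $\cO$, and $(\mathrm{B})$ when $\lambda\notin\cO$. We use the Baer--Krull theorem \cite[\S 10.1]{bcr}: every ordering of the residue field of a valuation ring is induced by an ordering of the fraction field for which the ring is convex.

Suppose that $\lambda$ is a unit, with residue $\bar{\lambda}>0$. Take the Gauss extension of $\cO$ to $R(x,z_{2},\dots,z_{r})$. The residue of $z_{1}^{2}$ is a polynomial of degree $3$ in $x$, so it is not a square. The valuation therefore extends uniquely to $F$, with residue field $\kappa(S_{\bar{\lambda}})$. This field has orderings of both kinds \eqref{two}, and their lifts prove $(\mathrm{A})$.

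Suppose that $\lambda\notin\cO$, so that $\epsilon=\lambda^{-1/2}$ is in the maximal ideal. In the coordinates $\xi=\epsilon x$ and $\zeta=\epsilon z/x$, the equation of $S_{\lambda}$ is
\[q(\zeta)=(1+\epsilon/\xi)(1-\epsilon\xi).\]
Take the Gauss extension of $\cO$ to $R(\xi,\zeta_{2},\dots,\zeta_{r})$. The residue $1-\zeta_{2}^{2}-\dots-\zeta_{r}^{2}$ of $\zeta_{1}^{2}$ is not a square. We obtain a valuation ring $\cV_{0}$ of $F$ with residue field $L(\xi)$, where $L$ is the function field of the sphere $q=1$ over $\kappa$.

Choose an ordering of $L$. Extend it to $L(\xi)$ in the two ways which make $\xi$ infinitesimal over $L$, one with $\xi<0$ and one with $\xi>0$, and lift both to $F$. The elements $1/x=\epsilon/\xi$ and $x/\lambda=\epsilon\xi$ lie in the maximal ideal of $\cV_{0}$. Thus $x<-1$ in the first lift and $0<x<\lambda$ in the second. The inverse image $\cV\subseteq\cV_{0}$ of $L[\xi]_{(\xi)}$ is convex for both lifts and satisfies $\cV\cap R=\cO$. Both lifts induce the chosen ordering on its residue field $L$. This proves $(\mathrm{B})$.

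The last statement follows from Lemma \ref{invariance}.
\end{proof}
\end{proposition}

\begin{corollary}\label{unbounded}
The varieties $S_{\lambda}$ are all stably birational over $R$ if and only if $R$ is archimedean.

Moreover, for all integers $N,e\ge 0$ there is a real number $\lambda>0$ such that no pair of mutually inverse birational maps between $S_{1}\times\A^{N}$ and $S_{\lambda}\times\A^{N}$ is given by quotients of real polynomials of degree at most $e$.
\begin{proof}
The first statement follows from Theorem \ref{nonarch}, since $R$ is archimedean exactly when it has no proper convex subring. For fixed $N$ and $e$, the existence of such a pair of maps is a first order condition on $\lambda$. Indeed, it says that for some choice of coefficients certain polynomials of bounded degree are, or are not, divisible by the equations of the two hypersurfaces. If it held for every positive $\lambda\in\R$, then by Tarski's transfer principle it would hold for every positive $\lambda$ in every real closed field. This contradicts the first statement.
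\end{proof}
\end{corollary}

\section{Isotopies in several variables}

Let $d\ge 2$ and let $F_{1},\dots,F_{s}\in\R[x_{1},\dots,x_{d}]$ be elliptic. Their degrees are even and their real zero sets are compact. Let $G$ be the group of affine automorphisms of $\R^{d}$. Let $\Omega\subseteq G^{s}$ be the open set of those $g=(g_{i})$ for which the real zero sets of the polynomials $F_{i}\circ g_{i}$ are pairwise disjoint. Set
\[F_{g}=\prod_{i}F_{i}\circ g_{i},\qquad n=\sum_{i}\deg F_{i}.\]

\begin{theorem}\label{isotopy}
Assume $r\ge 2^{d}$ and $r\ge n-2$. The birational class of $X_{F_{g}}\times\PP^{(r-1)n+2}$ is a locally constant function of $g\in\Omega$.
\begin{proof}
Fix a compact subset $C\subseteq\Omega$. An affine map close to the identity is a product of $d$ affine maps close to the identity, each of which changes only one coordinate. So it is enough to compare $g,g'\in C$ in the following situation. They differ in a single entry, $g'_{i}=g_{i}\circ h^{-1}$. After renaming the coordinates as $(\bar{x},y)$ we have
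\[h(\bar{x},y)=(\bar{x},y+\eta(\bar{x},y)),\]
where $\eta$ is an affine function whose coefficients are smaller than a constant depending only on $C$.

Write $\Psi=F_{i}\circ g_{i}$ and $F_{g}=\Phi\Psi$. Put
\[\beta=\frac{\Phi^{2}}{\Phi^{2}+\Psi^{2}},\qquad\phi=y+\eta\beta.\]
The polynomial $\Phi^{2}+\Psi^{2}$ is elliptic and has no real zero. In the formula
\[\partial_{y}\beta=\frac{2\Phi\Psi(\Psi\,\partial_{y}\Phi-\Phi\,\partial_{y}\Psi)}{(\Phi^{2}+\Psi^{2})^{2}}\]
the numerator has smaller degree than the denominator. Hence $(1+|(\bar{x},y)|)\,\partial_{y}\beta$ is bounded on $\R^{d}$, uniformly for $g\in C$. As $0\le\beta\le 1$, we get $\partial_{y}\phi>0$ on $\R^{d}$ for small $\eta$. By transfer, over every real closed extension of $\R$ the function $\phi$ is everywhere defined and strictly increasing in $y$.

Let $k=\R(\bar{x})$. Factor $\Phi$ and $\Psi$ in $k[y]$, and let $E=E_{\Phi}\times E_{\Psi}$ be the product of the fields defined by their irreducible factors, repeated according to multiplicity. Let $\theta\in E$ be the class of $y$. By ellipticity, $E$ has degree $n$ and $F_{g}=c\Nm(y-\theta)$ for some $c\in\R^{*}$. Define $\theta'=\theta$ on $E_{\Phi}$ and $\theta'=\theta+\eta(\bar{x},\theta)$ on $E_{\Psi}$. Then $F_{g'}$ is a positive constant multiple of $c\Nm(y-\theta')$. The real zero sets of $F_{g}$ and $F_{g'}$ are bounded, so neither $\theta$ nor $\theta'$ lies in $k$. Thus $\ell=y-\theta$ and $\ell'=y-\theta'$ are pencils.

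Let $L$ be one of the fields making up $E$, and consider the real closure of any ordering of $L(y)$. There $\beta(\bar{x},\theta)$ equals $0$ if $L$ is a factor of $E_{\Phi}$, and $1$ if it is a factor of $E_{\Psi}$. In both cases $\phi(\bar{x},\theta)=\theta'$, so
\[\frac{\phi(\bar{x},y)-\theta'}{y-\theta}>0.\]
The field $L(y)$ has transcendence degree $d$ over $\R$, hence this quotient is a sum of $2^{d}\le r$ squares. Therefore $\ell\to\ell'$. The same argument applied to $g'$ and $h^{-1}$ gives $\ell'\to\ell$. Theorem \ref{criterion} now gives the required birational equivalence over $k$, and hence over $\R$.
\end{proof}
\end{theorem}

\end{document}
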